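\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathbf T}
\newcommand{\dd}{\,\mathrm{d}}

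\begin{document}

\title[Sixth moments on compact arithmetic surfaces]
{Sixth moments of Hecke--Maass forms and dihedral Maass forms on compact arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u_j$ be the $L^2$-normalized Hecke--Maass forms on the compact hyperbolic surface attached to a maximal order of a rational quaternion division algebra. We prove the essentially optimal bound $\sum_{t_j\le T}\|u_j\|_6^6\ll T^{2+\varepsilon}$. Hence almost all of them satisfy the Iwaniec--Sarnak $L^p$-norm conjecture for every $p\le6$, and have sup-norm $O(t_j^{1/3+\varepsilon})$. We prove the corresponding statements for the sparse family of dihedral Maass forms, both on compact Shimura curves of arbitrary level and in the non-compact setting considered by Huang. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{$L^p$-norms}

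Let $X$ be a compact hyperbolic surface and let $\phi$ be an $L^2$-normalized eigenfunction of the Laplacian with eigenvalue $1/4+t_\phi^2$. Sogge's estimates \cite{So88} give
\[
 \|\phi\|_6\ll t_\phi^{1/6},\qquad \|\phi\|_\infty\ll t_\phi^{1/2},
\]
and his bounds for the other $L^p$-norms follow by interpolation. The exponent $p=6$ is critical: it is the one at which concentration at a point and concentration along a geodesic are both extremal. Blair--Sogge \cite{BS} gained a power of $\log t_\phi$ at this exponent. Much more should be true. In line with Berry's random wave model \cite{Be}, Sarnak \cite{Sa} and Iwaniec--Sarnak \cite{IS} conjectured that
\begin{equation}\label{eqn:conj}
 \|\phi\|_p\ll_\varepsilon t_\phi^{\varepsilon},\qquad 2\le p\le\infty .
\end{equation}

For Hecke eigenfunctions on compact arithmetic surfaces, Iwaniec--Sarnak \cite{IS} proved $\|\phi\|_\infty\ll t_\phi^{5/12+\varepsilon}$, and Marshall \cite{Ma} saved a small power for $2<p<6$. More is known on the modular surface, where Fourier expansions are available. There Buttcane--Khan \cite{BK} evaluated the fourth moment under the Lindel\"of Hypothesis, Ki \cite{Ki} proved \eqref{eqn:conj} for $p\le4$ unconditionally, and Zhu \cite{Zhu} has recently obtained the asymptotic formula. Jung \cite{Ju} proved the sup-norm exponent $3/8$ for almost all forms. We know of no case of \eqref{eqn:conj} with $p>4$ in the literature, even along a subsequence.

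In this paper we reach the critical exponent on compact surfaces, for almost all forms. Let $B$ be an indefinite quaternion division algebra over $\QQ$ of discriminant $D$, let $\OO\subset B$ be a maximal order, and let $\Gamma\subset\SL_2(\RR)$ be its group of units of norm one. Let $(u_j)_{j\ge0}$ be an orthonormal basis of Hecke--Maass forms on $X=\Gamma\backslash\HH$, with spectral parameters $t_j$. About $cT^2$ of them have $|t_j|\le T$.

\begin{theorem}\label{thm:full}
For $T\ge1$ we have
\[
 \sum_{|t_j|\le T}\|u_j\|_6^6\ll_{D,\varepsilon}T^{2+\varepsilon}.
\]
\end{theorem}

Since $\|u_j\|_6\gg1$, this is best possible apart from the $\varepsilon$.

\subsection{Dihedral Maass forms}

A theorem about almost all eigenfunctions says nothing about dihedral forms, of which there are only $O(T)$ up to height $T$. We treat them separately, in two settings.

(a) \emph{Compact surfaces.} Let $U\subset B^\times(\A_f)$ be any open compact subgroup. A Maass form of level $U$ is an $\SO(2)U$-invariant vector $\phi$ in an irreducible infinite-dimensional automorphic representation $\pi$ of $B^\times(\A)$ with central character of finite order. Then $|\phi|$ is a function on
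\[
 X_U=B^\times\A^\times\backslash B^\times(\A)/\SO(2)U,
\]
a finite union of compact hyperbolic surfaces, possibly with elliptic points. We call $\phi$ dihedral if the Jacquet--Langlands transfer of $\pi$ is induced from a Hecke character $\eta$ of a real quadratic field $E$. Let $\mathcal D$ be any orthonormal family of dihedral forms of level $U$.

Such forms exist for every $B$. Take $E$ inert at all $p\mid D$, and take $\eta$ trivial at infinity and different from its Galois conjugate $\eta^c$ at each of these primes. Multiplying $\eta$ by unramified Gr\"ossencharacters gives $\asymp T$ forms of one level with $t_\phi\le T$.

(b) \emph{The forms of Maass.} As in Huang \cite{Hu}, let $q\equiv1\pmod 4$ be a prime greater than $8$ such that $E=\QQ(\sqrt q)$ has narrow class number one. Let $\epsilon_q$ be the fundamental unit, put $T_k=\pi k/\log\epsilon_q$ and $a_k(n)=\sum_{\mathrm N((\beta))=n}|\beta/\beta^c|^{iT_k}$, and let
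\[
 \phi_k(z)=2\sqrt y\sum_{n\ge1}a_k(n)K_{iT_k}(2\pi ny)\cos(2\pi nx),\qquad k\ge1 .
\]
These are cusp forms on $\Gamma_0(q)$ with quadratic nebentypus. Let $\mathcal D=\{\phi_k/\|\phi_k\|_2\}$.

In setting (b), Luo \cite{Luo} proved \eqref{eqn:conj} for $p\le4$, and Humphries--Khan \cite{HK} found the asymptotic formula for the fourth moment. Huang \cite{Hu} proved $\|\phi\|_\infty\ll t_\phi^{3/8+\varepsilon}$ and deduced $\|\phi\|_6\ll t_\phi^{1/8+\varepsilon}$.

\begin{theorem}\label{thm:dihedral}
In both settings, for $T\ge1$ we have
\[
 \sum_{\phi\in\mathcal D,\ t_\phi\le T}\|\phi\|_6^6\ll T^{1+\varepsilon}.
\]
The implied constant depends only on $\varepsilon$ and on $(B,U)$, respectively $q$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\varepsilon>0$ be small. The bounds
\[
 \|\phi\|_p\ll\begin{cases}T^{\varepsilon},&2\le p\le6,\\ T^{1/3-2/p+\varepsilon},&6\le p\le\infty,\end{cases}
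\]
hold for all but $O(T^{2-\varepsilon})$ of the forms $\phi=u_j$ with $T<t_j\le2T$, and for all but $O(T^{1-\varepsilon})$ of the forms $\phi\in\mathcal D$ with $T<t_\phi\le2T$. Moreover, at almost every point $z$ we have $\phi(z)\ll_{z,\varepsilon}(1+t_\phi)^{1/6+\varepsilon}$ for every $\phi\in\mathcal D$.
\end{corollary}

\begin{remark}
We do not prove \eqref{eqn:conj} at $p=6$ for every form. Proposition \ref{prop:stopping} below is valid for each form, but we can bound its right-hand side optimally only on average.
\end{remark}

\subsection{Key ideas}

The first step does not use arithmetic. Around each point we take the largest ball on which the mean of $|\phi|^2$ is abnormally large, as in the Calder\'on--Zygmund decomposition. By maximality that mean is still bounded, so a localized form of Sogge's estimate controls the sixth moment on the ball. The total area of such balls is controlled by Chebyshev's inequality. On a compact surface the outcome is
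\begin{equation}\label{eqn:key}
 \|\phi\|_6^6\ll1+t_\phi\sum_{1\le t_j\le t_\phi}\frac{|\langle|\phi|^2,u_j\rangle|^2}{t_j}.
\end{equation}
Thus a quantity of degree six in $\phi$ is bounded by one of degree four. Hezari--Rivi\`ere \cite{HR} and Sogge \cite{So16} were the first to improve $L^p$ bounds through the mass of small balls, using its maximum over balls of one radius. For the mass of automorphic forms in small balls and its variance, see Young \cite{Yo} and Humphries \cite{Hum}.

It remains to bound the quantum variance $\sum_\phi|\langle|\phi|^2,u\rangle|^2$. For fixed test functions this was studied by Nelson \cite{Ne} on compact quotients and by Huang--Lester \cite{HuL} for the forms $\phi_k$. We need sharp bounds for test functions $u$ of every frequency up to nearly $t_\phi$.

For Theorem \ref{thm:full} we follow the strategy of Nelson \cite{Ne} and Khayutin--Nelson--Steiner \cite{KNS}: the variance is bounded by the norm of a theta function, which is estimated on a Siegel domain by counting pairs of quaternions of equal norm. Our test vectors are analytic continuations of Maass forms, in the sense of Bernstein--Reznikov \cite{BR}. After inserting a high power of the Laplacian, only quaternions close to the centre survive, and the count reduces to the divisor bound.

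For Theorem \ref{thm:dihedral}, Ichino's formula leads to a first moment of Rankin--Selberg $L$-functions over Gr\"ossencharacters. We bound it by Waldspurger's formula and Reznikov's method for geodesic periods \cite{Re}.

In \S\ref{sec:prelim} we collect the tools. Inequality \eqref{eqn:key} is proved in \S\ref{sec:stopping}, and the two variance bounds in \S\ref{sec:full} and \S\ref{sec:dihedral}. The theorems are deduced in \S\ref{sec:proofs}. Implied constants may depend on the surface, the level, and the small positive numbers $\varepsilon$ and $\delta$. The Laplacian $\Delta$ is non-negative, $\mu$ is the hyperbolic area, and $T$ is large.

\section{Preliminaries}\label{sec:prelim}

\subsection{A local $L^6$ bound}

Let $\mathcal B(z,r)$ be a hyperbolic ball in $\HH$. For a function $\phi$ on $\HH$, put
\[
 M_r(z)=r^{-2}\int_{\mathcal B(z,r)}|\phi|^2\dd\mu .
\]
The following estimate is due to Sogge \cite{So16}. We include a short proof.

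\begin{lemma}\label{lemma:local}
There is an absolute constant $0<r_0\le1$ such that, if $\Delta\phi=(1/4+t^2)\phi$ on $\HH$ and $1/t\le r\le r_0/2$, then
\[
 \int_{\mathcal B(z,r)}|\phi|^6\dd\mu\ll t\,r^3M_{2r}(z)^3 .
\]
\end{lemma}

\begin{proof}
Fix a closed hyperbolic surface $Y$ in which balls of radius $r_0$ embed. Let $\chi$ be a cutoff equal to $1$ on $\mathcal B(z,r)$, supported in $\mathcal B(z,3r/2)$, with $\nabla^j\chi\ll r^{-j}$. Regard $w=\chi\phi$ as a function on $Y$, and put $m=\|\phi\|_{L^2(\mathcal B(z,2r))}$. Caccioppoli's inequality gives $\|\nabla\phi\|_{L^2(\mathcal B(z,3r/2))}\ll tm$. Hence
\[
 \|w\|_2\le m,\qquad \|(\Delta-1/4-t^2)w\|_2\ll tm/r .
\]
Let $w_n$ be the part of $w$ on which $\sqrt\Delta\in[n-1,n)$. These bounds imply $\sum_n(1+r|n-t|)^2\|w_n\|_2^2\ll m^2$. By \cite{So88} we have $\|w_n\|_6\ll n^{1/6}\|w_n\|_2$. Therefore
\[
 \|w\|_6^2\ll m^2\sum_{n\ge1}\frac{n^{1/3}}{(1+r|n-t|)^2}\ll\frac{t^{1/3}m^2}{r},
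\]
and we take the cube.
\end{proof}

\subsection{The Jacquet--Langlands correspondence}\label{subsec:JL}

We return to the setting of Theorem \ref{thm:full}. For an integer $n\ne0$, let $\OO(n)$ be the set of elements of $\OO$ of norm $n$. Those of negative norm act on $\HH$ by $z\mapsto\gamma\bar z$. By multiplicity one, each $u_j$ is an eigenfunction of all the operators $|n|^{-1/2}\sum_{\gamma\in\Gamma\backslash\OO(n)}u(\gamma z)$, say with eigenvalues $\lambda_j(n)$. For $j\ge1$, that is, for non-constant $u_j$, the series
\[
 u_j^*(x+iy)=\sqrt y\sum_{n\ne0}\lambda_j(n)K_{it_j}(2\pi|n|y)e(nx)
\]
are distinct newforms on $\Gamma_0(D)$ (see \cite{JL}). Here $e(x)=e^{2\pi ix}$.

Put $G=\SL_2(\RR)$, and let $n(x)$ and $a(y)$ act on $\HH$ by $\tau\mapsto\tau+x$ and $\tau\mapsto y\tau$. The $u_j^*$ generate mutually orthogonal representations $V_j\subset L^2(\Gamma_0(D)\backslash G)$. A smooth vector $\varphi\in V_j$ has an expansion $\varphi(n(x)a(y))=\sum_{n\neq0}\lambda_j(n)|n|^{-1/2}W(ny)e(nx)$, and the Rankin--Selberg method gives
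\begin{equation}\label{eqn:Kirillov}
 \|\varphi\|^2\asymp L(1,\Ad u_j^*)\int_{\RR^\times}|W(y)|^2\frac{\dd y}{|y|}
\end{equation}
(see \cite[\S2.2]{MV}). Here $L(1,\Ad u_j^*)=(2+|t_j|)^{o(1)}$ (see \cite{HL}).

For $\tau_1,\tau_2\in\HH$ put
\[
 \xi=\frac{\tau_1+\bar\tau_2}{2},\quad \upsilon=\frac{\tau_1-\bar\tau_2}{2i},\quad
 u_j^*(\tau_1,\tau_2)=\sqrt\upsilon\sum_{n\ne0}\lambda_j(n)K_{it_j}(2\pi|n|\upsilon)e(n\xi).
\]
Since $\Re\upsilon>|\Im\xi|$, the series converges. It is holomorphic in $(\tau_1,\bar\tau_2)$ and agrees with $u_j^*$ on the diagonal. Define
\[
 \varphi_j(s)=u_j^*\big(s(iT^{-2}),\,s(i)\big),\qquad s\in G .
\]

\begin{lemma}\label{lemma:vector}
We have $\varphi_j\in V_j$, and $\|\varphi_j\|\gg T^{-\varepsilon}$ if $T<t_j\le2T$. For fixed $T$, the norm $\|\varphi_j\|$ decays exponentially in $t_j$.
\end{lemma}

\begin{proof}
In the line model, the translate of the spherical vector attached to $\tau\in\HH$ is $b\mapsto(\Im\tau/|b-\tau|^2)^{1/2+it_j}$. This extends to the family of smooth vectors $b\mapsto(\upsilon/((b-\tau_1)(b-\bar\tau_2)))^{1/2+it_j}$, holomorphic in $(\tau_1,\bar\tau_2)$; compare \cite{BR}. By uniqueness of analytic continuation, their images in $V_j$ are the functions $s\mapsto u_j^*(s\tau_1,s\tau_2)$.

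For $\varphi_j$ we have, with $\upsilon_0=(1+T^{-2})/2$,
\[
 W(y)=\sqrt{|y|\upsilon_0}\,K_{it_j}(2\pi|y|\upsilon_0)\,e^{2\pi y\upsilon_0}e^{-2\pi y/T^2}.
\]
The formula $K_{it}(x)=\frac12\int_\RR e^{-x\cosh v+itv}\dd v$ shows that $\sqrt x\,e^xK_{it}(x)\gg1$ for $x\ge C(1+t^2)$, with $C$ a large constant. So for $T<t_j\le2T$ we have $W\gg1$ on $[2CT^2,4CT^2]$, and \eqref{eqn:Kirillov} gives the lower bound. Shifting the contour gives $|K_{it}(x)|\le e^{-\kappa t}K_0(x\cos\kappa)$. Taking $\kappa>0$ small in terms of $T$ proves the last claim.
\end{proof}

Let $\mathcal S(c)=\{n(x)a(y)k:0\le x\le1,\ y\ge c,\ k\in\SO(2)\}$.

\begin{lemma}\label{lemma:Siegel}
There is $c=c(D)>0$ such that $\|\Psi\|^2\ll\int_{\mathcal S(c)}|\Psi(s)|^2\dd s$ for all $\Psi\in\bigoplus_jV_j$.
\end{lemma}

\begin{proof}
As $D$ is squarefree, the translates of $\mathcal S(\sqrt3/(2D))$ by the Atkin--Lehner involutions $w_Q$, $Q\mid D$, cover $\Gamma_0(D)\backslash G$ (see \cite[\S2]{HT}). Every newform satisfies $u_j^*(w_Q\tau)=\pm\sum_{b=0}^{Q-1}u_j^*((\tau+b)/Q)$, where the sign is the M\"obius function of $Q$. The same identity therefore holds for $\Psi$. Finally, the maps $\tau\mapsto(\tau+b)/Q$ send $\mathcal S(c')$ into $\mathcal S(c'/Q)$.
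\end{proof}

\subsection{Two period formulas}\label{subsec:periods}

Here and in \S\ref{sec:dihedral} we are in setting (a) or (b). The latter corresponds to $B=M_2(\QQ)$ and $X_U=\Gamma_0(q)\backslash\HH$. After shrinking $U$ we may assume $U=\prod_pU_p$. Let $S$ consist of $\infty$ and the primes at which $B$ is ramified or $U_p$ is not maximal. We write $L^S$ for an $L$-function without its factors at $S$, and we identify representations with their transfers to $\GL_2$.

Representations of level $U$ have bounded conductor, and their spaces of $\SO(2)U$-fixed vectors have bounded dimension. In particular only finitely many fields $E$ occur in $\mathcal D$, and the characters $\eta$ have bounded conductor. We choose an orthonormal basis of the discrete spectrum of $X_U$ consisting of pure tensors.

\begin{lemma}\label{lemma:Ichino}
Let $\phi\in\mathcal D$ be attached to $(E,\eta)$, with $T<t_\phi\le2T$, and put $\psi=\eta/\eta^c$. Let $u$ be a basis element in a representation $\sigma$, with $1\le t_u\le T$. Then, with $\chi_E$ the quadratic character of $E$,
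\[
 |\langle|\phi|^2,u\rangle|^2\ll\frac{T^\varepsilon}{T\,t_u}\,
 |L(\tfrac12,\sigma)L(\tfrac12,\sigma\otimes\chi_E)|\,
 \frac{|L^S(\frac12,\sigma\times\psi)|}{L^S(1,\Ad\sigma)} .
\]
\end{lemma}

\begin{proof}
Expand $\phi\in\pi$ in boundedly many orthonormal pure tensors. For pure unit vectors $f_1,f_2,f_3$ in $\pi,\bar\pi,\sigma$, Ichino's formula \cite[Theorem 1.1]{Ic} states that
\[
 \Big|\int f_1f_2f_3\Big|^2=c\,\frac{L^S(\frac12,\pi\times\bar\pi\times\sigma)}{L^S(1,\Ad\pi)^2L^S(1,\Ad\sigma)}\prod_{v\in S}I_v .
\]
Here $c$ depends only on $B$, $S$ and the measures, and $I_v$ is the integral over $B_v^\times/\QQ_v^\times$ of the product of the three normalized matrix coefficients.

At a finite place $v\in S$ we have $I_v\ll1$. This is trivial if $B_v$ is a division algebra. Otherwise, $\pi_v$ is tempered and $\sigma_v$ satisfies the Kim--Sarnak bound \cite{KS}. So the integrand is bounded by a constant times the power $5/2$ of the Harish-Chandra function, which is integrable (see \cite[\S2.5]{MV}). At infinity, Watson's computation \cite{Wat} and Stirling's formula give
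\[
 I_\infty\ll\frac{|\Gamma(\frac14+\frac{it_u}2)|^4\prod_\pm|\Gamma(\frac14+it_\phi\pm\frac{it_u}2)|^2}{|\Gamma(\frac12+it_\phi)|^4\,|\Gamma(\frac12+it_u)|^2}\ll\frac1{T\,t_u}.
\]
Finally, $L(s,\pi\times\bar\pi\times\sigma)=L(s,\sigma)L(s,\sigma\otimes\chi_E)L(s,\sigma\times\psi)$. Also $L(1,\Ad\pi)=L(1,\chi_E)L(1,\psi)\gg T^{-\varepsilon}$, by the classical zero-free region for Hecke $L$-functions. The finite Euler factors at $S$ are $\asymp1$.
\end{proof}

We also need the theorems of Waldspurger \cite{Wal}, Tunnell \cite{Tu} and Saito \cite{Sai}. Let $\TT$ be the torus with rational points $E^\times/\QQ^\times$, so that $[\TT]=\TT(\QQ)\backslash\TT(\A)$ is compact. Let $\psi$ be a character of $[\TT]$ and $\sigma$ a cuspidal representation of $\PGL_2(\A)$. Suppose that $E,\psi,\sigma$ are unramified outside $S$ and that $L(\frac12,\sigma\times\psi)\ne0$. Then there is a quaternion algebra $B'\supset E$, split outside $S$ and at $\infty$, such that $\sigma$ transfers to a representation $\sigma'$ of $B'^\times$ and none of the non-negative Hermitian forms
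\[
 \alpha_v(f)=\int_{\TT(\QQ_v)}\langle\sigma_v'(h)f,f\rangle\,\psi_v(h)\dd h
\]
vanishes identically. Fix a maximal order of $B'$ containing the integers of $E$. If $\varphi=\otimes\varphi_v\in\sigma'$ is a product of unit vectors, spherical for this order outside $S$, then
\begin{equation}\label{eqn:Waldspurger}
 \Big|\int_{[\TT]}\varphi\,\psi\Big|^2=c\,\frac{L^S(\frac12,\sigma\times\psi)}{L^S(1,\Ad\sigma)}\prod_{v\in S}\alpha_v(\varphi_v),
\end{equation}
where $c>0$ depends only on $B',E,S$ and the measures. In particular $L^S(\frac12,\sigma\times\psi)\ge0$.

\section{A stopping time argument}\label{sec:stopping}

In this section $X$ is either a finite union of compact quotients of $\HH$, not necessarily arithmetic, or $\Gamma_0(q)\backslash\HH$. We let $u$ run over an orthonormal basis of the discrete spectrum, and $E_{\mathfrak a}$ over the Eisenstein series, if there are any. Let $\phi$ be a bounded eigenfunction on $\HH$ (on one copy of $\HH$ for each component of $X$) with $T<t_\phi\le2T$. Suppose that $|\phi|$ descends to $X$ and $\|\phi\|_2=1$. Put
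\[
 \mathcal M(\phi)=1+\sup_z\int_{\mathcal B(z,1)}|\phi|^2\dd\mu,
\]
so that $\mathcal M(\phi)\ll1$ if $X$ is compact, and
\[
 V_H(\phi)=\sum_{1\le t_u\le H}\frac{|\langle|\phi|^2,u\rangle|^2}{t_u}
 +\sum_{\mathfrak a}\int_{-H}^H\frac{|\langle|\phi|^2,E_{\mathfrak a}(\cdot,\frac12+it)\rangle|^2}{1+|t|}\dd t .
\]

\begin{proposition}\label{prop:stopping}
For $1\le H\le T$ we have
\[
 \|\phi\|_6^6\ll\mathcal M(\phi)^3(T/H)^2+\mathcal M(\phi)\,T\,V_H(\phi).
\]
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set of radii $r=2^{-j}r_0$ with $1/T\le r\le r_0/4$, and let $r_1\asymp1/T$ be the smallest. Put $\Lambda=C\mathcal M(\phi)$, where $C=C(X)$ is large. In particular $M_{r_0/2}\le\Lambda$ and $M_{r_0}\le\Lambda$ everywhere. For $z\in X$ let $r(z)$ be the largest $r\in\mathcal R$ with $M_r(z)>\Lambda$, and let $r(z)=r_1$ if there is none. Put $X_r=\{z:r(z)=r\}$. Then
\begin{equation}\label{eqn:stop}
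 M_{4r}\le\Lambda\ \text{ on }X_r,\qquad M_r>\Lambda\ \text{ on }X_r\ \text{ if }r>r_1 .
\end{equation}
Lifting $X_r$ to $\HH$ and averaging over balls, we have
\[
 \int_{X_r}|\phi|^6\dd\mu\ll r^{-2}\int_X\Big(\int_{\mathcal B(w,r)\cap X_r}|\phi|^6\dd\mu\Big)\dd\mu(w).
\]
Suppose that $\mathcal B(w,r)$ contains a point $z\in X_r$. Then $\mathcal B(w,r)\subset\mathcal B(z,2r)$, so the inner integral is $\ll Tr^3\Lambda^3$ by Lemma \ref{lemma:local} and \eqref{eqn:stop}. Also $\mathcal B(z,r)\subset\mathcal B(w,2r)$, so $M_{2r}(w)>\Lambda/4$ if $r>r_1$. Summing over $r$, we get
\begin{equation}\label{eqn:levelsets}
 \|\phi\|_6^6\ll\Lambda^3+\Lambda^3T\sum_{r\in\mathcal R}r\,\mu\{w\in X:M_{2r}(w)>\Lambda/4\}.
\end{equation}

Write $|\phi|^2=g+f$, where $g$ is the projection to the span of the $u$ with eigenvalue less than $5/4$. These are finitely many bounded functions, so $\|g\|_\infty\ll1$. The heat kernel of $\HH$ at time $r^2$ is positive, and it is $\gg r^{-2}$ up to distance $2r$. Hence
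\[
 M_{2r}\ll e^{-r^2\Delta}|\phi|^2\le\|g\|_\infty+|e^{-r^2\Delta}f| .
\]
As $C$ is large, Chebyshev's inequality shows that the measure in \eqref{eqn:levelsets} is $\ll\Lambda^{-2}\|e^{-r^2\Delta}f\|_2^2$. Now $\sum_{r\in\mathcal R}re^{-2r^2\lambda}\ll\lambda^{-1/2}$. By Parseval's identity,
\[
 \sum_{r\in\mathcal R}r\,\|e^{-r^2\Delta}f\|_2^2\ll V_H(\phi)+H^{-1}\|\phi\|_4^4 .
\]
Since $\|\phi\|_4^4\le\|\phi\|_2\|\phi\|_6^3$, we arrive at
\[
 \|\phi\|_6^6\ll\Lambda^3+\Lambda TV_H(\phi)+\Lambda(T/H)\|\phi\|_6^3 .
\]
Solving this quadratic inequality for $\|\phi\|_6^3$ proves the proposition.
\end{proof}

\section{Quantum variance of Hecke--Maass forms}\label{sec:full}

We use the notation of \S\ref{subsec:JL}. Fix a small $\delta>0$ and let $1\le H\le T^{1-2\delta}$. In this section $u$ runs over the basis elements with $1\le t_u\le H$. We write $P\lesssim Q$ for $P\ll T^{O(\delta)}Q$, with an absolute constant in the exponent, and we call a quantity negligible if it is $O(T^{-100})$.

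\begin{proposition}\label{prop:full}
We have
\[
 \mathcal V:=\sum_{T<t_j\le2T}\sum_u|\langle|u_j|^2,u\rangle|^2\lesssim TH .
\]
\end{proposition}

\subsection{The pre-trace formula}

Let $A$ be an integer, large in terms of $\delta$, and put
\[
 \Psi_u=\sum_{j\ge1}\Big(\frac{1/4+t_j^2}{T^2}\Big)^A\langle|u_j|^2,u\rangle\,\varphi_j .
\]
By orthogonality and Lemmas \ref{lemma:vector} and \ref{lemma:Siegel},
\begin{equation}\label{eqn:V<<}
 \mathcal V\lesssim\sum_u\int_{\mathcal S(c)}|\Psi_u(s)|^2\dd s .
\end{equation}
For $s=n(x)a(y)k$ let $\tau_1=s(iT^{-2})$ and $\tau_2=s(i)$, with imaginary parts $y_1$ and $y_2=y$. Let $\xi,\upsilon$ be as before. Changing $x$ translates $\xi$ and fixes $\upsilon$. The two points are at distance $2\log T$, so
\begin{equation}\label{eqn:upsilon}
 T^{-2}\le y_1/y_2\le T^2,\qquad |\upsilon|^2=y_1y_2\cosh^2(\log T)\asymp T^2y_1y_2 .
\end{equation}

For $\Re w>0$, the point-pair invariant $e^{-w\cosh d}$ has Selberg transform $2\sqrt{2\pi/w}\,K_{it}(w)$. In the variable $\ell=\cosh d$ the Laplacian is $\mathcal L=-\partial_\ell(\ell^2-1)\partial_\ell$. For $\gamma\in\OO(n)$ define
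\[
 F_\gamma(z)=T^{-2A}e(n\xi)\,\big(\mathcal L^Ae^{-2\pi|n|\upsilon\ell}\big)\Big|_{\ell=\cosh d(z,\gamma z)} .
\]
Applying the $n$-th Hecke operator to the pre-trace formula, we obtain
\[
 \sum_{j\ge1}\Big(\frac{1/4+t_j^2}{T^2}\Big)^A\lambda_j(n)\sqrt\upsilon\,K_{it_j}(2\pi|n|\upsilon)e(n\xi)\,|u_j(z)|^2
 =\frac\upsilon4\sum_{\gamma\in\OO(n)}F_\gamma(z).
\]
The constant eigenfunction is killed by $\mathcal L$. The inner product of the left side with $u$ is the $n$-th term of the Fourier expansion of $\Psi_u$. So Parseval's identity in $x$ turns \eqref{eqn:V<<} into
\begin{equation}\label{eqn:V<<N}
 \mathcal V\lesssim\int_c^\infty\!\!\int_{\SO(2)}T^2y_1y_2\,\mathcal N\dd k\frac{\dd y}{y^2},\qquad
 \mathcal N=\sum_{n\ne0}\sum_u\Big|\Big\langle\sum_{\gamma\in\OO(n)}F_\gamma,u\Big\rangle\Big|^2 .
\end{equation}

Write $\gamma=(a+\omega)/2$, where $a\in\ZZ$ is the trace of $\gamma$, and $\omega\in\OO$ has trace zero and norm $m$. As $B$ is a division algebra, $m\ne0$ unless $\omega=0$. Given $z$, choose $g\in G$ with $g(i)=z$ and introduce coordinates by
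\[
 g^{-1}\omega g=\begin{pmatrix}\omega_2&\omega_3+\omega_1\\ \omega_3-\omega_1&-\omega_2\end{pmatrix}.
\]
Then
\[
 4n=a^2+m,\qquad m=\omega_1^2-\omega_2^2-\omega_3^2,\qquad 4|n|\ell=a^2+\omega_1^2+\omega_2^2+\omega_3^2 .
\]
It follows that
\[
 |e(n\xi)e^{-2\pi|n|\upsilon\ell}|=e^{-2\pi R},\qquad R=\tfrac14y_1(a^2+\omega_1^2)+\tfrac14y_2(\omega_2^2+\omega_3^2).
\]

\begin{lemma}\label{lemma:F}
We have $F_\gamma(z)\ll e^{-\pi R}$.
\end{lemma}

\begin{proof}
Put $w=2\pi|n|\upsilon$, $Z_1=w\ell$ and $Z_2=w^2(\ell^2-1)$. On functions of $Z_1,Z_2$ we have $-\mathcal L=Z_2\partial^2+2Z_1\partial$, where $\partial=\partial_{Z_1}+2Z_1\partial_{Z_2}$. So $e^{Z_1}\mathcal L^Ae^{-Z_1}$ is a fixed polynomial of degree at most $A$ in $Z_1,Z_2$. By \eqref{eqn:upsilon} we have $\upsilon\ll T^2\min(y_1,y_2)$, whence $Z_1\ll T^2R$. Also $Z_2=\pi^2\upsilon^2(a^2+\omega_1^2)(\omega_2^2+\omega_3^2)\ll T^2R^2$. Thus $F_\gamma\ll(1+R)^{2A}e^{-2\pi R}$.
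\end{proof}

We keep $z$ in a compact fundamental domain, so the points $(\omega_1,\omega_2,\omega_3)$ are uniformly separated. If $y>T^3$, then $R\ge y^{1/3}|n|\ell$, and this range of \eqref{eqn:V<<N} is negligible. From now on $c\le y\le T^3$, and so $T^{-2}\ll y_1\le T^5$.

\subsection{Elliptic elements with a large angle}

If $\omega=0$, then $F_\gamma$ is constant and does not contribute to $\mathcal N$. We can discard many more elements. Put $\vartheta=HT^{\delta-1}\le T^{-\delta}$.

\begin{lemma}\label{lemma:elliptic}
The elements $\gamma$ with $m\ge4n\vartheta^2>0$ may be omitted from $\mathcal N$, at the cost of a factor $2$ and a negligible error.
\end{lemma}

\begin{proof}
Such an element has a fixed point $z_\gamma$. Put $\kappa=m/(4n)\in[\vartheta^2,1]$ and $v=\sinh^2d(z,z_\gamma)$. Then $\omega_2^2+\omega_3^2=mv$, so that
\[
 \ell=1+2\kappa v,\qquad R\ge ny_1+\tfrac14y_2v,\qquad -\mathcal L=\kappa^{-1}\partial_vv\partial_v+\partial_vv^2\partial_v .
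\]
We unfold the sum over the $\Gamma$-conjugacy class of $\gamma$ and use the mean value property of $u$. The inner product of this sum with $u$ is a bounded multiple of
\[
 \overline{u(z_\gamma)}\int_0^\infty F_\gamma\,b(v)\dd v,
\]
where $\sqrt{1+v}\,b(v)$ is the spherical function of $u$. Writing $v=|\zeta|^2$ with $\zeta\in\RR^2$, we have
\[
 b=\frac1{2\pi\sqrt{1+|\zeta|^2}}\int_0^{2\pi}\Big(\sqrt{1+|\zeta|^2}+\zeta_1\cos\theta+\zeta_2\sin\theta\Big)^{-1/2+it_u}\dd\theta .
\]
Thus the derivatives of $b$ of order $j$ in $\zeta$ are $\ll H^j(1+v)^{O_j(1)}$. In the variable $\zeta$, the operator $\mathcal L$ has order two, and its coefficients are polynomials with coefficients $O(1/\kappa)$. It is symmetric with respect to $\mathrm dv$, with no boundary term at $v=0$. Moving $\mathcal L^A$ onto $b$, we find
\[
 \int_0^\infty F_\gamma\,b\dd v\ll\Big(\frac{H^2}{\kappa T^2}\Big)^A\int_0^\infty e^{-2\pi R}(1+v)^{O_A(1)}\dd v\ll T^{-2A\delta}e^{-2\pi ny_1}.
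\]
Each elliptic class of norm $n$ has a representative with fixed point in the fundamental domain, hence with entries $O(\sqrt n)$. So there are $O(n^2)$ classes. Since $y_1\gg T^{-2}$, $\|u\|_\infty\ll T$, and there are $O(T^2)$ forms $u$, the lemma follows for $A$ large.
\end{proof}

\subsection{Counting lattice points}

The remaining elements form a set which is stable under conjugation by $\Gamma$. They satisfy
\begin{equation}\label{eqn:remaining}
 \omega\ne0,\qquad m\le2\vartheta^2a^2 .
\end{equation}

\begin{lemma}\label{lemma:count}
We have $\displaystyle\mathcal N\lesssim\frac H{Ty_1}+\frac1{\sqrt{y_1y_2}}$.
\end{lemma}

\begin{proof}
By Bessel's inequality in $u$, it is enough to bound
\[
 \int_X\sum_{n\ne0}\Big(\sum_{\gamma\in\OO(n),\ \eqref{eqn:remaining}}|F_\gamma(z)|\Big)^2\dd\mu(z).
\]
By Lemma \ref{lemma:F} we may restrict to $R\le T^\delta$. Then
\begin{equation}\label{eqn:box}
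 a^2+\omega_1^2\le4T^\delta/y_1,\qquad\omega_2^2+\omega_3^2\le4T^\delta/y_2\lesssim1 .
\end{equation}

Suppose first that $y_1\le4T^\delta$. We fix $z$ and count the pairs $\gamma,\gamma'$ with $a^2+m=a'^2+m'$. By \eqref{eqn:remaining} and \eqref{eqn:box}, all three coordinates of $\omega$ are $\lesssim L$, where
\[
 L=\vartheta y_1^{-1/2}+y_2^{-1/2}\lesssim y_1^{-1/2}.
\]
Since $\omega_2,\omega_3\lesssim1$, there are $\lesssim L$ choices for $\omega$. This remains true when $L$ is small, because $\omega\ne0$.

If $m\ne m'$, then $\omega$ and $\omega'$ determine the non-zero integer $a^2-a'^2$. By the divisor bound there are $\lesssim L^2$ such pairs. If $m=m'$, then $a'=\pm a$ and $|\omega_1'^2-\omega_1^2|\lesssim1$, so each $\gamma$ has $\lesssim1$ partners. There are $\lesssim y_1^{-1/2}$ values of $a$, and hence $\lesssim Ly_1^{-1/2}$ such pairs. The total is $\lesssim Ly_1^{-1/2}$, as required.

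Now suppose that $y_1>4T^\delta$. Then \eqref{eqn:box} forces $a=0$, $m<0$ and $y_2\lesssim1$. As $z$ varies over the fundamental domain, only $\lesssim1$ elements $\gamma$ occur in all. Each acts as a reflection, and $\omega_1^2=|m|\sinh^2\rho$, where $\rho$ is the distance from $z$ to its axis. By Lemma \ref{lemma:F}, the integral of $|F_\gamma|^2$ over the fundamental domain is $\ll y_1^{-1/2}$. This proves the lemma.
\end{proof}

\subsection{Completion of the proof}

The mean of $y_1^{1/2}$ over $k\in\SO(2)$ is $y^{1/2}$ times the value at distance $2\log T$ of the spherical function with parameter $0$. It is therefore $\ll y^{1/2}T^{-1}\log T$. Inserting Lemma \ref{lemma:count} in \eqref{eqn:V<<N}, we get
\[
 \mathcal V\lesssim\int_c^{T^3}\!\!\int_{\SO(2)}\big(THy+T^2\sqrt{y_1y}\big)\dd k\frac{\dd y}{y^2}\lesssim TH\int_c^{T^3}\frac{\dd y}y\lesssim TH .
\]
This proves Proposition \ref{prop:full}.

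\section{Quantum variance of dihedral Maass forms}\label{sec:dihedral}

We use the notation of \S\ref{subsec:periods}, and write $\mathcal D(T)=\{\phi\in\mathcal D:T<t_\phi\le2T\}$.

\begin{proposition}\label{prop:dihedral}
For $H=T^{1-2\delta}$ we have $\sum_{\phi\in\mathcal D(T)}V_H(\phi)\ll T^\varepsilon$.
\end{proposition}

\subsection{A first moment}

Fix $E$, and identify $\TT(\RR)$ with $\RR^\times$. Let $\mathcal C(T)$ be the set of characters $\psi$ of $[\TT]$ which are unramified outside $S$, have conductor below a fixed bound, and satisfy $\psi_\infty(a)=a^{i\nu}$ for $a>0$, with $|\nu|\le4T$.

\begin{lemma}\label{lemma:first}
Let $\sigma$ be a cuspidal representation of $\PGL_2(\A)$ of bounded conductor, unramified outside $S$, with spectral parameter $1\le t\le T$. Then, uniformly in $\sigma$,
\[
 \sum_{\psi\in\mathcal C(T)}L^S(\tfrac12,\sigma\times\psi)\ll T\,L^S(1,\Ad\sigma).
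\]
\end{lemma}

\begin{proof}
There are finitely many possible algebras $B'$. We fix one and consider the $\psi$ with non-zero central value that lead to it.

\emph{Finite places.} Let $p\in S$. We claim that there is an open compact subgroup $U_p'$, independent of $\sigma$ and $\psi$, which fixes a unit vector $f\in\sigma_p'$ with $\alpha_p(f)\gg1$.

If $p$ splits in $E$, conjugate $\TT$ to the diagonal torus. In the Kirillov model $\alpha_p(f)=|\int f\psi_p\dd^\times y|^2$, and we take $f$ proportional to $\psi_p^{-1}\mathbf 1_{\ZZ_p^\times}$. This is a combination of the translates of the newvector by $\left(\begin{smallmatrix}1&b/p^e\\0&1\end{smallmatrix}\right)$, with $b\in\ZZ$ and $e$ bounded. So its level is bounded.

If $p$ does not split, then $\TT(\QQ_p)$ is compact. Since $\alpha_p\ne0$, there is a unit vector $f$ on which the torus acts by $\psi_p^{-1}$, and $\alpha_p(f)$ is the volume of the torus. For square-integrable $\sigma_p$ there are only finitely many pairs $(\sigma_p,\psi_p)$, so the claim is clear. Otherwise $\sigma_p'$ is induced from a character $\chi$ of the Borel subgroup $P$ of $\PGL_2(\QQ_p)=P\,\TT(\QQ_p)$, and $f$ is proportional to $bh\mapsto\chi(b)\psi_p^{-1}(h)$. Its level is bounded in terms of the conductors of $\chi$ and $\psi_p$. This proves the claim.

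Fix an orthonormal basis of the $U_p'$-fixed vectors of $\sigma_p'$. It has bounded size. By taking the trace of $\alpha_p$, we see that for each $\psi$ one of its members has $\alpha_p\gg1$.

\emph{The infinite place.} Conjugate $\TT(\RR)$ to the diagonal torus. Realize $\sigma_\infty'$ on $L^2(\RR)$, where $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts, up to a power of $\sgn\det g$, by
\[
 (gf)(x)=\frac{|\det g|^{1/2+it}}{|bx+d|^{1+2it}}\,f\Big(\frac{ax+c}{bx+d}\Big).
\]
For $f\in C_c^\infty(0,\infty)$, a change of variables gives
\[
 \alpha_\infty(f)=\Big|\int_0^\infty f(x)\,x^{-1/2+i(t+\nu)}\dd x\Big|^2 .
\]
Let $\kappa>0$ be a small constant. Choose a smooth $f\ge0$ supported in $[1,1+\kappa/T]$, with $\|f\|_2=1$ and $\|f\|_1\gg T^{-1/2}$. Let $g$ lie in a small fixed neighbourhood $\Omega$ of the identity. Then $gf$ is supported in a subinterval of $[1/2,2]$ of length $O(\kappa/T)$. On this interval the phase $(t+\nu)\log x-2t\log|bx+d|$ varies by $O(\kappa)$. Hence
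\[
 \alpha_\infty(gf)\gg1/T\qquad\text{for all }g\in\Omega\text{ and }\psi\in\mathcal C(T).
\]

\emph{Bessel's inequality.} Let $\varphi$ run over the boundedly many pure tensors whose components are $f$ at infinity, one of our basis vectors at each prime in $S$, and the spherical unit vector elsewhere. By \eqref{eqn:Waldspurger}, for every $g\in\Omega$,
\[
 \frac1T\sum_\psi\frac{L^S(\frac12,\sigma\times\psi)}{L^S(1,\Ad\sigma)}
 \ll\sum_\varphi\sum_\psi\Big|\int_{[\TT]}\varphi(hg)\psi(h)\dd h\Big|^2
 \ll\sum_\varphi\int_{[\TT]}|\varphi(hg)|^2\dd h .
\]
Now average over $g\in\Omega$. All $\varphi$ are invariant under one fixed open compact group $U'$. The map $g\mapsto hg$ from $\Omega U'$ to the automorphic quotient has bounded multiplicity, uniformly for $h$ in the compact set $[\TT]$. So $\int_\Omega|\varphi(hg)|^2\dd g\ll\|\varphi\|^2=1$, which proves the lemma.
\end{proof}

\subsection{The discrete spectrum}

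For $\phi\in\mathcal D(T)$, the character $\psi=\eta/\eta^c$ lies in $\mathcal C(T)$ and has $\nu=\pm2t_\phi$. There are boundedly many $\phi\in\mathcal D$ with a given $t_\phi$. So Lemmas \ref{lemma:Ichino} and \ref{lemma:first} give
\[
 \sum_{\phi\in\mathcal D(T)}|\langle|\phi|^2,u\rangle|^2\ll\frac{T^\varepsilon}{t_u}\sum_E|L(\tfrac12,\sigma)L(\tfrac12,\sigma\otimes\chi_E)|,\qquad1\le t_u\le T .
\]
For Maass newforms of bounded level and trivial nebentypus, the approximate functional equation and the spectral large sieve \cite{DI} give the standard bound $\sum_{t_\sigma\le Y}|L(\frac12,\sigma)|^2\ll Y^{2+\varepsilon}$. It applies to the twists $\sigma\otimes\chi_E$ as well. By Cauchy--Schwarz and a dyadic decomposition,
\[
 \sum_{\phi\in\mathcal D(T)}\sum_{1\le t_u\le H}\frac{|\langle|\phi|^2,u\rangle|^2}{t_u}\ll T^\varepsilon .
\]
This proves Proposition \ref{prop:dihedral} in setting (a).

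\subsection{The continuous spectrum}

In setting (b), the Fricke involution fixes $\phi_k^2$ and exchanges the two cusps, so we need only consider $E_\infty$. Unfolding, and using the factorization of $\sum a_k(n)^2n^{-s}$ in \cite[\S4]{Hu}, we have
\[
 \int\phi_k^2\,E_\infty(\cdot,s)\dd\mu
 =\frac{\Gamma(\frac s2)^2\Gamma(\frac s2+iT_k)\Gamma(\frac s2-iT_k)}{4\pi^s\Gamma(s)}\cdot
 \frac{\zeta(s)L(s,\chi_E)L(s,\phi_{2k})}{(1+q^{-s})\zeta(2s)} .
\]
Recall from \cite[(1.2)]{Hu} that
\begin{equation}\label{eqn:norm}
 \|\phi_k\|_2^2=T_k^{o(1)}e^{-\pi T_k}.
\end{equation}
Let $\phi=\phi_k/\|\phi_k\|_2\in\mathcal D(T)$ and $|t|\le H$. Stirling's formula, the convexity bounds for $\zeta(s)$ and $L(s,\chi_E)$, and the classical bound for $1/\zeta(1+2it)$ give
\[
 |\langle|\phi|^2,E_\infty(\cdot,\tfrac12+it)\rangle|^2\ll T^{\varepsilon-1}|L(\tfrac12+it,\phi_{2k})|^2 .
\]
Huang \cite[Theorem 4]{Hu} proved that $\sum_{K<k\le2K}|L(\frac12+it,\phi_k)|^2\ll K^{1+\varepsilon}$ for $|t|\ll K^{1-\varepsilon}$. So the sum of the last display over $\mathcal D(T)$ is $O(T^\varepsilon)$. Integrating against $\mathrm dt/(1+|t|)$ completes the proof of Proposition \ref{prop:dihedral}.

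\section{Sixth moments}\label{sec:proofs}

In the non-compact case we need one more bound.

\begin{lemma}\label{lemma:cusp}
In setting \textup{(b)} we have $\mathcal M(\phi)\ll T^\varepsilon$ for $\phi\in\mathcal D(T)$.
\end{lemma}

\begin{proof}
Using the Fricke involution we may assume that $y=\Im z\gg1$. The ball $\mathcal B(z,1)$ has Euclidean width $O(y)$ and lies between the heights $y/3$ and $3y$. Also $|a_k(n)|\le d(n)$. By Parseval's identity and \eqref{eqn:norm},
\[
 \int_{\mathcal B(z,1)}|\phi|^2\dd\mu\ll T^\varepsilon y\sum_{n\ge1}d(n)^2\int_{y/3}^{3y}e^{\pi T_k}K_{iT_k}(2\pi nv)^2\frac{\dd v}v .
\]
We use the standard bounds $e^{\pi t}K_{it}(x)^2\ll|t^2-x^2|^{-1/2}$ and $|K_{it}(x)|\le K_0(x)$. By the first, the integral is $O(1/T)$ for $n\le T_k/y$. By the second, it is $O(e^{-(4-\pi)ny})$ for $n>T_k/y$. Summing over $n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:full} and \ref{thm:dihedral}]
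It suffices to treat the range $(T,2T]$ for large $T$. Apply Proposition \ref{prop:stopping} with $H=T^{1-2\delta}$. By Proposition \ref{prop:full} and a dyadic decomposition in $t_u$, we have $\sum_{T<t_j\le2T}V_H(u_j)\ll T^{1+O(\delta)}$. Together with Weyl's law, this gives
\[
 \sum_{T<t_j\le2T}\|u_j\|_6^6\ll T^{2+4\delta}+T\cdot T^{1+O(\delta)}.
\]
Similarly, Proposition \ref{prop:dihedral}, Lemma \ref{lemma:cusp} and the bound $\#\mathcal D(T)\ll T$ give
\[
 \sum_{\phi\in\mathcal D(T)}\|\phi\|_6^6\ll T^{1+4\delta+\varepsilon}.
\]
Since $\delta$ is arbitrary, both theorems follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Chebyshev's inequality, $\|\phi\|_6\le T^\varepsilon$ outside exceptional sets of the stated sizes. The mean value property and H\"older's inequality give
\[
 |\phi(z)|^6\ll T^2\int_{\mathcal B(z,1/t_\phi)}|\phi|^6\dd\mu .
\]
On a compact surface this ball projects with bounded multiplicity, so $\|\phi\|_\infty\ll T^{1/3}\|\phi\|_6$. In setting (b) we may assume $y\gg1$. The same argument then applies for $y\le T$, while for $y>T$ the Fourier expansion gives $\phi(z)\ll T^{1/6+\varepsilon}$ (see \cite[\S2.1]{Hu}). The other values of $p$ follow from H\"older's inequality.

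Finally, by Theorem \ref{thm:dihedral} the function $\sum_{\phi\in\mathcal D}(1+t_\phi)^{-1-\varepsilon}|\phi(z)|^6$ is integrable for every $\varepsilon>0$. It is therefore finite almost everywhere, which proves the last assertion.
\end{proof}

\end{document}
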